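# Non-perturbative localization for the skew-shift, and continuity of Lyapunov exponents at the critical Gevrey index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove large deviation estimates and continuity of the Lyapunov exponent for all analytic $SL(2,\mathbb R)$ cocycles over a strongly Diophantine skew-shift, with no largeness assumption. For skew-shift Schrödinger operators, we prove localization wherever the exponent is positive, for each phase and almost every frequency. In particular, the potential $2\lambda\cos(2\pi\alpha n^2)$ gives Anderson localization for every $|\lambda|>1$ and almost every $\alpha$. The same proof gives continuity for one-frequency cocycles in the endpoint Gevrey class $G^2$.

## 1. Introduction

Let $T=T_\omega:(x,y)\mapsto(x+y,y+\omega)$ be the skew-shift on $\mathbb T^2=(\mathbb R/\mathbb Z)^2$. For $A:\mathbb T^2\to SL(2,\mathbb R)$, put
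$$A_n=(A\circ T^{n-1})\cdots(A\circ T)A,\qquad u_n=\tfrac1n\log\|A_n\|,\qquad L_n=\int u_n .$$
The Lyapunov exponent is $L=\lim L_n=\inf L_n$. The Schrödinger operator
$$(H_{\omega,p}\psi)(n)=\psi(n+1)+\psi(n-1)+v(T_\omega^np)\psi(n)$$
corresponds to $A=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}$. We denote its exponent by $L(\omega,E)$.

### Previous results

For analytic cocycles over Diophantine circle rotations, large deviation estimates hold a priori and $L$ is continuous. Positivity of $L$ implies localization for almost every frequency [BG, GS, BJ]. No such general theory has been available for the skew-shift.

* Bourgain, Goldstein and Schlag [BGS] proved large deviations, continuity and localization at **large coupling**, with localization holding outside a small set of frequencies and phases. Klein [K2] extended this to transversal Gevrey potentials. Further large-coupling results treat fixed phases [SY] (following [B1]), frequency-independent thresholds [T] and vector frequencies [WPP].
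* Chan, Goldstein and Schlag [CGS] assume only $L>0$, but must discard a set of energies.
* Han, Lemm and Schlag [HLS] give a finite-scale criterion that assumes a large deviation bound. Their Remark 1.2 points out that no a priori bound is known for the skew-shift.
* Some special models are understood without large coupling. The cosine model has some point spectrum for a positive-measure set of frequencies [B2]. Krüger [Kr] treats one potential near one energy. Shi and Wen [SW] prove localization at all couplings for the tangent potential, using its algebraic structure.

For $v=2\lambda\cos2\pi x$, Herman's bound [H] gives $L>0$ when $|\lambda|>1$. Nevertheless, localization was known only for sufficiently large $|\lambda|$.

For one-frequency Gevrey cocycles, $L$ is continuous in $G^s$ when $s<2$ [K1, CGYZ, W] and can be discontinuous when $s>2$ [GWYZ, XZ]. Xu and Zhang [XZ] record the endpoint $s=2$ as unsettled.

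### New results

Fix $\beta>1$. Let $DC(\kappa)$ be the set of $\omega$ such that
$$\|k\omega\|:=\operatorname{dist}(k\omega,\mathbb Z)\ge \frac{\kappa}{k\log^\beta(2+k)}\qquad(k\ge1).$$
Almost every $\omega$, and every $\omega$ of bounded type, lies in some $DC(\kappa)$.

Let $\mathcal G(\rho,\Lambda)$ be the set of $A:\mathbb T^2\to SL(2,\mathbb R)$ with
$$\sum_{k,l}\|\hat A(k,l)\|\,e^{\rho(|k|+\sqrt{|l|})}\le\Lambda,\tag{1}$$
equipped with the uniform distance. These cocycles are analytic in $x$ and $G^2$ in $y$. Every analytic cocycle lies in some $\mathcal G(\rho,\Lambda)$. We write $|X|$ for Lebesgue measure and set $\tau=1/1000$.

**Theorem 1.** Fix $\kappa,\rho,\Lambda>0$. The following hold uniformly for $(\omega,A)\in DC(\kappa)\times\mathcal G(\rho,\Lambda)$.

(a) $L_n\to L$ uniformly. In particular, $L$ is jointly continuous in $(\omega,A)$.

(b) For every $\delta>0$ and all $n\ge n_1(\delta)$,
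$$\sup u_n\le L+\delta,\qquad |\{|u_n-L|>\delta\}|\le e^{-n^\tau}.$$

(c) If $L\ge\gamma>0$ and $n\ge n_2(\gamma)$, then
$$|\{|u_n-L|>n^{-\tau}\}|\le e^{-n^\tau}.$$
On $\{L\ge\gamma\}$, the function $L$ has modulus of continuity $C_\gamma\exp(-c|\log t|^\tau)$ for small $t$.

**Theorem 2.** Let $v:\mathbb T^2\to\mathbb R$ satisfy (1) for some $\rho,\Lambda>0$. Fix $x,y\in[0,1]$ and $\nu\in\{0,\frac12\}$, and put $p_\omega=(x,y+\nu\omega)$. For almost every $\omega\in[0,1]$, the operator $H_{\omega,p_\omega}$ has pure point spectrum in $\{E:L(\omega,E)>0\}$. Every eigenfunction with eigenvalue $E$ in this set satisfies
$$\lim_{|n|\to\infty}\frac{\log(|\psi(n)|^2+|\psi(n-1)|^2)}{2|n|}=-L(\omega,E).$$

The case $\nu=0$ is a fixed phase. The case $\nu=\frac12$ produces the sequence $\alpha n^2$.

**Corollary 3.** Let $|\lambda|>1$ and $\theta,\xi\in\mathbb R$. For almost every $\alpha$, the operator with potential
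$$2\lambda\cos2\pi(\alpha n^2+\xi n+\theta)$$
has a complete set of exponentially decaying eigenfunctions.

**Corollary 4.** Over a circle rotation by $\omega\in DC(\kappa)$, the Lyapunov exponent is continuous on $G^2(\mathbb T,SL(2,\mathbb R))$. For a $G^2$ potential, each phase and almost every frequency, localization holds in $\{L>0\}$.

By [XZ], continuity fails in every $G^s$ with $s>2$ for these same frequencies. Thus the exponent $\frac12$ on $|l|$ in (1) is sharp. We do not prove the conjectured positivity of $L$ for the cosine model with $0<|\lambda|\le1$.

### Method

We use the scheme of Klein [K2], which builds on [BGS]. At each scale, the cocycle is replaced by a Fourier truncation that is bounded on a shrinking complex strip. The avalanche principle passes to the next scale, and subharmonicity upgrades a weak deviation bound to an exponential one. In [BGS, K2] this upgrade loses a power of the strip width. The induction therefore needs a polynomially small initial bound, which large coupling supplies.

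The main new step, Lemma 7, removes this loss when the width is $1/n$. The function $u_n$ is almost invariant for a time proportional to $n$. In that time a strip of height $1/n$ sweeps out a definite part of the torus. So smallness in $L^1$ forces smallness on *every* such strip. The initial estimate then needed is weak enough to follow from subadditivity and the pigeonhole principle.

## 2. Four lemmas

In Sections 2 and 3, the constants $C,c>0$ depend only on $\beta,\kappa,\rho,\Lambda$. Write $e(t)=e^{2\pi it}$ and
$$S_nf=\frac1n\sum_{j=0}^{n-1}f\circ T^j,\qquad \varepsilon_n=\|u_n-L_n\|_{L^1}.$$
Since $\|A^{\pm1}\|\le\Lambda$, for $j\ge0$ we have
$$0\le u_n\le C,\qquad |u_n\circ T^j-u_n|+|u_{n+j}-u_n|\le Cj/n.\tag{2}$$
Cutting $A_n$ into blocks of length $N\le n$ and averaging over the $N$ offsets gives
$$u_n\le S_nu_N+CN/n,\qquad L_n\le L_N+CN/n.\tag{3}$$

A *denominator* is the denominator $q$ of a continued fraction convergent $p/q$ of $\omega$. Recall that $|\omega-p/q|\le q^{-2}$, that $\|j\omega\|\ge1/(2q)$ for $0<j<q$, and that the next denominator is at most $1/\|q\omega\|$. Define
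$$h(n)=\begin{cases}1&\text{if $n$ or $n/2$ is a denominator},\\ \log^\beta(2+n)&\text{otherwise.}\end{cases}$$

The first lemma is Klein's approximation, with the smallest admissible order of truncation.

**Lemma 5.** There is $r=r(\rho,\Lambda)\in(0,1]$ with the following property. For every $N$ there is a continuous periodic plurisubharmonic function $\tilde u_N$ on a neighbourhood of
$$\Omega_N=\{(z,w):|\operatorname{Im}z|\le r,\ |\operatorname{Im}w|\le r/N\}$$
such that $0\le\tilde u_N\le C$ on $\Omega_N$ and $|\tilde u_N-u_N|\le1/N$ on $\mathbb T^2$.

*Proof.* Choose $D\ge1$ so that $N\Lambda^Ne^{-\rho DN}\le1$ for all $N\ge1$. Put $r=\min(1,\rho/(8\pi D))$. Let $\tilde A$ be the part of the Fourier series of $A$ with $|l|\le D^2N^2$. Then $\|A-\tilde A\|\le\Lambda e^{-\rho DN}$ on $\mathbb T^2$, so telescoping gives $\|A_N-\tilde A_N\|\le1$.

The retained modes satisfy $|l|/N\le D\sqrt{|l|}$. Hence $\|\tilde A\|\le\Lambda$ for $|\operatorname{Im}z|\le2r$ and $|\operatorname{Im}w|\le r/N$. This region contains $T^j\Omega_N$ for $0\le j<N$. Take $\tilde u_N=N^{-1}\log^+\|\tilde A_N\|$. ∎

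**Lemma 6.** For $n\ge N$,
$$\|S_nu_N-L_N\|_{L^1}\le Ch(n)(N/n)^{1/4}+2/N.$$

*Proof.* We may assume $M=n/N\ge16$. Put $\eta=M^{-1/4}$. Let $\chi$ be a smooth radial probability density supported in the unit disc of $\mathbb C$, and define
$$\varphi(x,y)=\iint\tilde u_N(x+\eta r\zeta,\ y+\eta r\zeta'/N)\,\chi(\zeta)\chi(\zeta')\,d^2\zeta\,d^2\zeta'.$$
Then $\tilde u_N\le\varphi\le C$ and $|\partial_y\varphi|\le CN/\eta$.

The mean of $\tilde u_N(x+it,y+it')$ over $\mathbb T^2$ is bounded and separately convex for $|t|\le r$, $|t'|\le r/N$. It therefore varies by at most $C\eta$ for $|t|\le\eta r$, $|t'|\le\eta r/N$. Thus
$$\|\varphi-\tilde u_N\|_{L^1}=\int(\varphi-\tilde u_N)\le C\eta.$$

Discard the Fourier modes of $\varphi$ with $|l|>l_0:=N\sqrt M$. The $L^2$ error is at most $CN/(\eta l_0)=C\eta$. Write what remains as $\int\varphi+f_0+f_1$, where $f_0$ contains the nonconstant modes with $k=0$, and $f_1$ those with $k\ne0$.

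Composition with $T^j$ moves the mode $(k,l)$ to $(k,l+jk)$. So $f_1\circ T^j$ is orthogonal to $f_1$ when $|j|>2l_0$, and
$$\|S_nf_1\|_{L^2}^2\le Cl_0/n=C\eta^2.$$

On $f_0$, the operator $S_n$ acts by the multipliers $m_l=n^{-1}\sum_{j<n}e(jl\omega)$, where $0<|l|\le l_0\le n/4$. In general,
$$|m_l|\le (n\|l\omega\|)^{-1}\le C\log^\beta(2+n)\,l_0/n.$$
If $n=q$ or $n=2q$ for a convergent $p/q$, then $\sum_{j<n}e(jlp/q)=0$. Comparing the two sums gives $|m_l|\le Cl_0/n$. In all cases $\|S_nf_0\|_{L^2}\le Ch(n)\eta^2$. Adding the errors proves the lemma. ∎

**Lemma 7.** If $\varepsilon\ge\varepsilon_n+1/n$, then for all $\delta>0$,
$$|\{|u_n-L_n|>\delta\}|\le C\exp\big(-c\,\delta\,(h(n)\varepsilon)^{-1/6}\big).$$

*Proof.* Put $\eta=(h(n)\varepsilon)^{1/6}$. Since $u_n$ is bounded, we may assume $\eta\le1/8$.

*Step 1: every thin strip is good.* Let $B=\mathbb T\times I$, where $I$ is any arc of length $1/n$. The strips $T^jB=\mathbb T\times(I+j\omega)$, $0\le j<n$, cover each point at most $Ch(n)$ times. For general $n$ this follows from the Diophantine condition. For $n=q$ or $2q$ it holds because any $q$ consecutive multiples of $\omega$ are $1/(2q)$-separated.

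Let $m=\lceil\eta^3n\rceil$. By (2),
$$\int_B|u_n-L_n|\le\frac1m\sum_{j<m}\int_{T^jB}|u_n-L_n|+\frac{C\eta^3}n\le\frac{Ch(n)\varepsilon}m+\frac{C\eta^3}n\le\frac{C\eta^3}n.$$
Set $U(z,w)=\tilde u_n(rz,rw/n)-L_n$. Then $|U|\le C$ for $|\operatorname{Im}z|,|\operatorname{Im}w|\le1$. Since $1/n\le\eta^3$, we obtain
$$\int_Q|U|\le C\eta^3\quad\text{for every axis-parallel unit square }Q\subset\mathbb R^2.\tag{4}$$

*Step 2: an upper bound near the real plane.* Consider harmonic measure in the strip $0<\operatorname{Im}z<1$, seen from a point $z$ at height $4\eta$. The upper boundary has mass $4\eta$. The density at $s\in\mathbb R$ is at most $C\eta^{-1}e^{-|s-\operatorname{Re}z|}$. The same holds in the reflected strip.

Apply this in each variable and use (4). For $|\operatorname{Im}z|=|\operatorname{Im}w|=4\eta$ we get
$$U(z,w)\le C\eta+C\eta^{-2}\eta^3\le C_1\eta.$$
By the maximum principle in each variable, $V:=C_1\eta-U\ge0$ whenever $|\operatorname{Im}z|,|\operatorname{Im}w|\le4\eta$.

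*Step 3: Cartan's estimate.* We use the following form. If $g\ge0$ is superharmonic in $|\zeta|<4$ and $g(0)\le1$, then
$$\int_{-1}^1e^{cg(t)}dt\le C.\tag{5}$$
To see this, write $g$ as a nonnegative harmonic function plus the Green potential of a measure $\mu$. By Harnack's inequality, the harmonic part and the potential of $\mu|_{\{|\zeta|\ge2\}}$ are at most $C$ on $[-1,1]$. The bound $g(0)\le1$ gives $\mu\{|\zeta|<2\}\le1/\log2$. The remaining potential is at most $\int_{|\zeta|<2}\log(8/|t-\zeta|)\,d\mu(\zeta)$, and Jensen's inequality gives (5).

Tile $\mathbb R^2$ by squares of side $\eta/2$. By (4), each contains a point $p$ with $V(p)\le C\eta$. For each real unit vector $\mathbf e$, apply (5) to $\zeta\mapsto V(p+\eta\zeta\mathbf e)/(C\eta)$. Integrating in polar coordinates about $p$ shows that the mean of $e^{cV/\eta}$ over the square is at most $C$.

Since $|U|\le V+C_1\eta$ on $\mathbb R^2$, summing over the squares that meet a period rectangle gives $\int_{\mathbb T^2}e^{c|u_n-L_n|/\eta}\le C$. Markov's inequality finishes the proof. ∎

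We next use the avalanche principle [GS, Proposition 2.2]. Suppose $B_1,\dots,B_m\in SL(2,\mathbb R)$ satisfy $\|B_j\|\ge\mu>m$, with $\mu$ large, and
$$\log\|B_{j+1}\|+\log\|B_j\|-\log\|B_{j+1}B_j\|<\tfrac12\log\mu\qquad(1\le j<m).\tag{6}$$
Then
$$\Big|\log\|B_m\cdots B_1\|+\sum_{j=2}^{m-1}\log\|B_j\|-\sum_{j=1}^{m-1}\log\|B_{j+1}B_j\|\Big|\le Cm/\mu.$$

Given $\gamma>0$, put
$$P_N=|\{|u_N-L_N|>\gamma/20\}|+|\{|u_{2N}-L_{2N}|>\gamma/20\}|.$$

**Lemma 8.** Let $N$ be large in terms of $\gamma$. Suppose $L_N\ge\gamma$ and $L_N-L_{2N}\le\gamma/10$. If $3\le n/N\le e^{\gamma N/2}$, then
$$\|u_n-S_n(2u_{2N}-u_N)\|_{L^1}\le C\Big(\frac Nn+\frac nNP_N\Big).$$

*Proof.* Put $m=\lfloor n/N\rfloor$, $g=2u_{2N}-u_N$ and $B_j=A_N\circ T^{(j-1)N}$. Outside a set of measure $mP_N$, all $\|B_j\|\ge\mu:=e^{0.95\gamma N}$, and the left side of (6) is at most $0.4\gamma N$. There the avalanche principle gives
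$$\Big|u_{mN}-\frac1m\sum_{j=0}^{m-1}g\circ T^{jN}\Big|\le C/m.$$
This difference is bounded everywhere, so its $L^1$ norm is at most $C/m+CmP_N$. Apply $S_N$, which turns the average into $S_{mN}g$. By (2), both $S_Nu_{mN}-u_n$ and $S_{mN}g-S_ng$ are $O(1/m)$. ∎

## 3. Proof of Theorem 1

Fix $\gamma\in(0,1)$. Let $J$ be an integer that is sufficiently large in terms of $\gamma,\beta,\kappa,\rho,\Lambda$.

### An initial scale always exists

Let $d_0$ be the least denominator $\ge2^J$, and let $d_{j+1}$ be the least denominator $\ge Jd_j$. The least denominator $\ge X$ is at most $CX\log^\beta(2+X)$. By induction, $\log d_j\le CJ\log J\le J^2$ for $j\le J$.

The sum $\sum_{j=1}^{J-1}(L_{d_{j-1}}-L_{d_{j+1}})$ telescopes and is at most $C$. Choose $j$ whose term is at most $C/J$, and put $N=d_{j-1}$ and $N_0=d_j$. By (3), for $n\in\{N_0,2N_0\}$,
$$L_{d_{j+1}}-C/J\le L_n\le L_N+C/J.$$
Hence $|L_n-L_N|\le C/J$. For these two values of $n$ we have $h(n)=1$, so (3) and Lemma 6 give
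$$\varepsilon_n=2\int(u_n-L_n)_+\le2\|S_nu_N-L_N\|_{L^1}+C/J\le CJ^{-1/4}.$$
Together with Lemma 7, this shows
$$2^J\le N_0\le e^{J^2},\qquad L_{N_0}-L_{2N_0}\le C/J,\qquad P_{N_0}\le Ce^{-c\gamma J^{1/24}}.\tag{7}$$

### The induction

Assume for now that $L_{N_0}\ge2\gamma$. Define
$$M_0=\lceil\exp(J^{1/25})\rceil,\qquad M_{k+1}=M_k^2,\qquad N_{k+1}=M_kN_k.$$
By induction, $M_k\le N_k$ and $\log N_k\le(\log M_k)^{50}$. We claim that for all $k\ge0$,
$$L_{N_k}\ge L_{N_0}-\gamma(1-2^{-k}),\qquad L_{N_k}-L_{2N_k}\le2^{-k}\gamma/10,\qquad P_{N_k}\le M_k^{-4}.\tag{8}$$
For $k=0$ this follows from (7).

Assume (8) for some $k$, and let $N_{k+1}\le n\le N_{k+2}$. Since $J$ is large,
$$M_k\le n/N_k\le M_k^3\le e^{\gamma N_k/2},\qquad h(n)\le M_k^{1/16}.$$
Lemma 8 at scale $N_k$ has error at most $C/M_k$. Integrating gives
$$|L_n-(2L_{2N_k}-L_{N_k})|\le C/M_k.\tag{9}$$
Combining Lemma 8 with Lemma 6, applied to $u_{N_k}$ and $u_{2N_k}$, gives $\varepsilon_n+1/n\le Ch(n)M_k^{-1/4}$. Lemma 7 now yields, for every $\delta>0$,
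$$|\{|u_n-L_n|>\delta\}|\le C\exp(-c\,\delta M_k^{1/48}).\tag{10}$$

Take $n=N_{k+1}$ and $n=2N_{k+1}$ in (9) and (10). We obtain
$$L_{N_{k+1}}\ge L_{N_k}-2^{-k}\gamma/5-C/M_k,\qquad L_{N_{k+1}}-L_{2N_{k+1}}\le C/M_k,$$
and $P_{N_{k+1}}\le C\exp(-c\gamma M_k^{1/48})$. Since $M_k\ge2^kM_0$ and $M_0$ is large, (8) follows for $k+1$.

In particular, $L\ge L_{N_0}-\gamma$. Consecutive ranges $[N_{k+1},N_{k+2}]$ share an endpoint, so summing (9) gives $|L_n-L|\le C/M_k$ in the $k$th range.

Every $n\ge e^{5J^2}$ lies in one of these ranges. It satisfies $n\ge N_0^5$ and $n\le N_{k+2}\le N_0M_k^4$, so $M_k\ge n^{1/5}$. Taking $\delta=n^{-\tau}/2$ in (10), we conclude that
$$|L_n-L|\le Cn^{-1/5},\qquad|\{|u_n-L|>n^{-\tau}\}|\le e^{-n^\tau}\qquad(n\ge e^{5J^2}).\tag{11}$$

### Proof of (a)

If $L_{N_0}\ge2\gamma$, we have shown $L_{N_0}-L\le\gamma$. Otherwise $L_{N_0}-L\le2\gamma$, because $L\ge0$. In either case (3) gives
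$$0\le L_n-L\le2\gamma+Ce^{J^2}/n\qquad(n\ge e^{J^2}).$$
Since $J$ is independent of $(\omega,A)$, the convergence is uniform. Each $L_n$ is continuous, so $L$ is continuous.

### Proof of (c)

The deviation estimate is (11), applied with $\gamma/2$ in place of $\gamma$.

It follows that for large $N$ the hypotheses of Lemma 8 hold, with $P_N\le2e^{-N^\tau}$. Take $n=N\lceil e^{N^\tau/2}\rceil$ there and use (11). This gives
$$|L-2L_{2N}+L_N|\le Ce^{-N^\tau/10}.$$
By telescoping, $L_N$ and $L_{2N}$ are $e^{CN}$-Lipschitz in $(\omega,A)$. For two points of $\{L\ge\gamma\}$ at small distance $t$, choosing $N=\lfloor c|\log t|\rfloor$ gives the stated modulus.

### Proof of (b)

We recall Weyl's estimate in the form
$$\Big\|S_n\varphi-\int\varphi\Big\|_\infty\le C\|\varphi\|_{C^5}\,n^{-1/3}.\tag{12}$$
For $\varphi=e(kx+ly)$ with $k\ne0$, differencing gives
$$|nS_n\varphi|^2\le n+\sum_{j=1}^n\|jk\omega\|^{-1}\le C(|k|n)^{4/3},$$
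because the points $jk\omega$, $0\le j\le n$, are separated by $\kappa/(|k|n\log^\beta(2+|k|n))$. For $k=0\ne l$ we have $|nS_n\varphi|\le Cl^2$. Summing the Fourier series proves (12).

By (a), fix $N$ so that $L_N\le L+\delta/2$ for all $(\omega,A)$. The functions $u_N$ are uniformly Lipschitz, so (12) and smoothing show that $S_nu_N\to L_N$ uniformly. By (3), $\sup u_n\le L+\delta$ for large $n$. If $L<\delta$, the deviation set is therefore empty. If $L\ge\delta$, apply (c). ∎

## 4. Eliminating resonant frequencies

A semi-algebraic set has *degree at most $B$*, where $B\ge2$, if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. In Sections 4 and 5 the number of variables is bounded, and exponents denoted by $C$ are absolute. We use three standard facts.

* **(S1)** A set defined from sets of degree at most $B$ by a first-order formula of bounded length has degree at most $B^C$. It has at most $B^C$ connected components [BPR].
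* **(S2)** If $X\subset[0,1]^d$ has degree at most $B$ and $0<\sigma\le1$, then the $\sigma$-neighbourhood of $\partial X$ has measure at most $B^C\sigma$ [Wo]. In particular, if $X$ contains no axis-parallel cube of side $\sigma$, then $|X|\le B^C\sigma$.
* **(S3)** Let $W\subset\mathbb R^3$ be bounded and of degree at most $B$. Up to a null set, its projection to a coordinate plane is a union of at most $B^C$ open cells. Over each cell, $W$ contains the graph of a real analytic function. The cells and graphs have degree at most $B^C$. This follows from cylindrical decomposition [BPR].

For $\nu=0$, estimates like the next one go back to Bourgain [B1]; see also [SY, Lemma 4.6]. We give a different proof, which also covers $\nu=\frac12$. Points of $\mathbb T^2$ are represented in $[0,1)^2$.

**Lemma 9.** There is an absolute constant $C_0$ with the following property. Let $K\ge2$ be an integer. Let $Z\subset[0,1]^3$ have degree at most $B$ and measure at most $(BK)^{-C_0}$. Then
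$$\big|\{\omega\in[0,1]:(\omega,T_\omega^np_\omega)\in Z\text{ for some }K\le|n|\le2K\}\big|\le B^{C_0}/K.$$

*Proof.* For real $t,a,b$ with $K\le|t|\le2K$, define the line
$$\ell_{t,a,b}(\omega)=\Big(\omega,\ \ x+ty+\big(\tfrac{t(t-1)}2+\nu t\big)\omega-b,\ \ y+(t+\nu)\omega-a\Big).$$
Its three coordinates have speeds comparable to $1$, $K^2$ and $K$. The curve $\Gamma_n(\omega)=(\omega,T^n_\omega p_\omega)$ consists of pieces of the lines $\ell_{n,a,b}$ with $a,b\in\mathbb Z$. Each piece has $\omega$-length $O(K^{-2})$.

*Step 1: one value of $n$.* Divide $[0,1]^3$ into cubes of side $1/K$. For $\Gamma_n(\omega)$ to lie in a given cube, the first and third coordinates confine $\omega$ to $O(1)$ intervals of length $O(K^{-2})$. The second coordinate then confines it to a set of measure $O(K^{-3})$. By (S2), $Z$ meets at most $B^CK^2$ cubes. Hence
$$|\Gamma_n^{-1}(Z)|\le B^C/K.\tag{13}$$

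*Step 2: lines with a long piece in $Z$.* Let $W$ be the set of real $(t,a,b)$, $K\le|t|\le2K$, for which $\ell_{t,a,b}^{-1}(Z)$ contains an interval of length $K^{-5}$. It has degree at most $B^C$ and diameter $O(K^2)$. We claim that its projections to the $(t,a)$-plane and the $(t,b)$-plane both have area less than $1$.

Suppose not. By (S3) and a rescaled (S2), there are a square $Q$ of side $\sigma=(BK)^{-C}$ and an analytic semi-algebraic map
$$Q\ni(t,s)\mapsto(t,a(t,s),b(t,s))\in W,$$
of degree at most $B^C$, with either $a\equiv s$ or $b\equiv s$. Put
$$\Phi(\omega,t,s)=\ell_{t,a(t,s),b(t,s)}(\omega),\qquad w=t-\tfrac12+\nu.$$
Then $1\le|w|\le3K$. The Jacobian determinant of $\Phi$ is $F\omega+G$, where
$$F=b_s-wa_s,\qquad G=a_s(b_t-y)-b_sa_t.$$
Equality of mixed partial derivatives gives
$$\partial_sG-\partial_tF=1\quad\text{if }a\equiv s,$$
$$\partial_s(G-yF/w)-\partial_t(F/w)=w^{-2}\quad\text{if }b\equiv s.$$
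Integrate the relevant identity against a nonnegative bump function in $Q$ with integral comparable to $\sigma^2$ and gradient $O(1/\sigma)$. This gives
$$\int_Q(|F|+|G|)\ge c\sigma^3K^{-2}.$$

On any interval $I\subset[0,1]$ we have $\int_I|F\omega+G|\,d\omega\ge c|I|^2(|F|+|G|)$. By the definition of $W$, it follows that
$$\int_{\Phi^{-1}(Z)}|\det D\Phi|\ge c\sigma^3K^{-12}.$$
A point where $\det D\Phi\ne0$ is isolated in its fibre. By (S1), each fibre contains at most $B^C$ such points. The area formula therefore bounds the last integral by $B^C|Z|$. For large $C_0$ this is a contradiction, and the claim follows.

*Step 3: counting.* Call a real $t$ *rich* if one of the two coordinate projections of $W_t=\{(a,b):(t,a,b)\in W\}$ contains an interval of length $1$. For each of the two projections, such $t$ form at most $B^C$ intervals or points. By Step 2 these intervals have length less than $1$. So at most $B^C$ integers are rich, and by (13) they contribute measure at most $B^C/K$.

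If $n$ is not rich, each connected component of $W_n$ contains at most one integer point. Hence there are at most $B^CK$ integer triples $(n,a,b)\in W$ with $n$ not rich. Each contributes $O(K^{-2})$.

Finally, only $O(K^4)$ integer triples give lines meeting the unit cube. For a triple outside $W$, the set $\ell_{n,a,b}^{-1}(Z)$ has at most $B^C$ components, each of length at most $K^{-5}$. These also contribute at most $B^C/K$ in total. ∎

## 5. Proof of Theorem 2

We follow the double-resonance strategy of [BG]. Fix a rational $\gamma>0$.

### Good sites

Using Hilbert–Schmidt norms, define
$$R_N(\omega,E,p)=\frac{\|A_{2N}(T^{-N}p)\|_{HS}^2}{\|A_N(p)\|_{HS}^2+\|A_N(T^{-N}p)\|_{HS}^2}.$$
For $B_1,B_2\in SL(2,\mathbb R)$ and a real unit vector $\mathbf e$,
$$\|B_2B_1\|_{HS}\le|B_2\mathbf e|\,\|B_1\|_{HS}+\|B_2\|_{HS}\,|B_1^{-1}\mathbf e|.\tag{14}$$
To see this, insert the orthogonal projections onto $\mathbf e$ and $\mathbf e^\perp$ between the two factors, and use $|B_1^{\mathsf T}\mathbf e^\perp|=|B_1^{-1}\mathbf e|$.

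Call $m\in\mathbb Z$ *$N$-good* if $R_N(\omega,E,T^mp_\omega)\ge2e^{2\gamma N}$. Let $\psi$ be a real solution of $H_{\omega,p_\omega}\psi=E\psi$, and put $\Psi_m=(\psi(m),\psi(m-1))$. By (14) and Cauchy–Schwarz, $R_N|\Psi_m|^2\le|\Psi_{m-N}|^2+|\Psi_{m+N}|^2$. So at an $N$-good site,
$$|\Psi_m|\le e^{-\gamma N}\max(|\Psi_{m-N}|,|\Psi_{m+N}|).\tag{15}$$

### Polynomial substitutes

For large $N$ and $|j|\le N$, there are real polynomials $v_{N,j}(\omega,p)$ of degree at most $N^8$ such that
$$|v_{N,j}(\omega,p)-v(T_\omega^jp)|\le e^{-N^2}\quad\text{on }[0,2]^3.$$
Indeed, truncate the Fourier series at $|k|,|l|\le N^5$ and replace each exponential by its Taylor polynomial.

Let $\tilde R_N$ be $R_N$ computed with these polynomials in place of the potential, and put
$$X_N(\omega,E)=\{p\in[0,1]^2:\tilde R_N(\omega,E,p)\le3e^{2\gamma N}\}.$$
This condition has degree at most $N^C$ jointly in $(\omega,E,p)$. On bounded sets, $R_N$ is $e^{O(N)}$-Lipschitz in the energy and the potential values. Consequently, if $E$ is fixed, $N$ is large and $|E'-E|\le e^{-\gamma N^2/2}$, then
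$$\{R_N(\omega,E,\cdot)<2e^{2\gamma N}\}\subset X_N(\omega,E')\subset\{R_N(\omega,E,\cdot)\le4e^{2\gamma N}\}.\tag{16}$$

Suppose also that $\omega\in\bigcup_\kappa DC(\kappa)$ and $L=L(\omega,E)>\gamma$. Apply Theorem 1(b), with $\delta<(L-\gamma)/3$, to the three matrices in $R_N$. Outside the three exceptional sets, $R_N\ge\frac14e^{(2L-6\delta)N}$. Thus, for large $N$,
$$|X_N(\omega,E')|\le3e^{-N^\tau}.\tag{17}$$

### The excluded frequencies

Let $D_1\ge2$ be an absolute integer, specified in Step 1 below. For an interval $I\subset[-N^{D_1},N^{D_1}]\cap\mathbb Z$, let $\tilde H_I(\omega)$ be the Dirichlet Schrödinger matrix on $I$ with potential $v_{N^{D_1},j}(\omega,p_\omega)$. Let $\mathcal E_N(\omega)$ be the union of the spectra of these matrices. It has at most $N^C$ elements, and its graph is defined by $N^C$ determinant equations of degree at most $N^C$.

Put $\sigma_N=e^{-N^\tau/3}$. Let $Z_N$ be the set of $(\omega,p)\in[0,1]^3$ for which some $E'\in\mathcal E_N(\omega)$ satisfies both conditions:

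* $p\in X_N(\omega,E')$;
* $X_N(\omega,E')$ contains no axis-parallel square of side $\sigma_N$.

By (S1), $Z_N$ has degree at most $N^C$. By (S2) and Fubini's theorem, $|Z_N|\le N^C\sigma_N$.

Apply Lemma 9 with $K=2^iN^{D_2}\le2N^{2D_2}$, $i\ge0$, where $D_2$ is a sufficiently large absolute integer. For large $N$, the resulting sets of frequencies have total measure at most $N^{-2}$. By the Borel–Cantelli lemma, for almost every $\omega$ and all large $N$,
$$(\omega,T_\omega^mp_\omega)\notin Z_N\qquad\text{for }N^{D_2}\le|m|\le2N^{2D_2}.\tag{18}$$
Fix $\omega\in\bigcup_\kappa DC(\kappa)$ that has this property for every rational $\gamma>0$.

### Decay of generalized eigenfunctions

Let $L(\omega,E)>\gamma$. Let $\psi$ be a real solution with $|\Psi_0|=1$ and $|\Psi_n|=O(1+|n|)$. From now on $N$ is large in terms of all these data.

*Step 1: $E$ is close to $\mathcal E_N(\omega)$.* By (17) and (S2), the complement of $X_{N^2}(\omega,E)$ in $[0,1]^2$ contains a square of side $N^{-C}$. Applying (12) to a bump function shows that every orbit segment of length $C_\omega\sigma^{-21}$ meets every square of side $\sigma$. Hence, for a suitable absolute $D_1$, there are $N^2$-good sites
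$$m_-\in[-N^{D_1},-1],\qquad m_+\in[1,N^{D_1}].$$
By (15), $|\Psi_{m_\pm}|=O(N^{D_1}e^{-\gamma N^2})$.

The restriction $\psi_I$ of $\psi$ to $I=[m_-,m_+-1]$ has norm at least $1$, and
$$\|(\tilde H_I(\omega)-E)\psi_I\|\le|\Psi_{m_-}|+|\Psi_{m_+}|+e^{-N^{2D_1}}\|\psi_I\|.$$
Since $\tilde H_I(\omega)$ is self-adjoint, some $E'\in\mathcal E_N(\omega)$ satisfies $|E-E'|\le e^{-\gamma N^2/2}$.

*Step 2: distant sites are good.* By (17), $X_N(\omega,E')$ contains no square of side $\sigma_N$. Therefore $\{\omega\}\times X_N(\omega,E')\subset Z_N$. By (16) and (18), every $m$ with $N^{D_2}\le|m|\le2N^{2D_2}$ is $N$-good.

*Step 3: iteration.* Given large $|n|$, take $N=\lceil|n|^{1/(2D_2)}\rceil$. Starting at $n$, we may iterate (15) a total of $\lfloor(|n|-N^{D_2})/N\rfloor$ times, since every site reached satisfies $N^{D_2}\le|m|\le2|n|$. This gives
$$|\Psi_n|\le e^{-\gamma|n|+o(|n|)}.$$
Letting $\gamma$ increase to $L(\omega,E)$ proves the upper bound in Theorem 2. The matching lower bound follows from $|\Psi_n|\ge1/\sup\|A_{|n|}\|$ and Theorem 1(b).

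By the Schnol–Simon theorem, spectrally almost every $E$ admits a nonzero solution that is $O(1+|n|)$. We have shown that every such $E$ with $L(\omega,E)>0$ is an eigenvalue. There are only countably many eigenvalues, so the spectrum in $\{L>0\}$ is pure point. ∎

## 6. Proofs of the corollaries

*Corollary 3.* Take $v=2\lambda\cos2\pi x$. For fixed $y$ and $z=e(x)$, the matrix $z^nA_n$ is a polynomial in $z$ whose value at $0$ has norm $|\lambda|^n$. Subharmonicity gives Herman's bound $L(\omega,E)\ge\log|\lambda|>0$ for all $\omega$ and $E$.

The first coordinate of $T_{2\alpha}^n(\theta,\xi+\alpha)$ is $\alpha n^2+\xi n+\theta$. So Theorem 2 with $\nu=\frac12$ gives the result for almost every $\alpha\in[0,\frac12]$. Replacing $(\alpha,\xi)$ by $(\alpha-\frac12,\xi+\frac12)$ leaves the potential unchanged, which covers $\alpha\in[\frac12,1]$. ∎

*Corollary 4.* A cocycle over the rotation is a skew-shift cocycle independent of $x$. Bounds $\|\partial^mA\|_\infty\le MK^m(m!)^2$ imply (1), with $\rho$ and $\Lambda$ depending only on $M$ and $K$. A sequence converging in $G^2$ therefore lies in a single $\mathcal G(\rho,\Lambda)$ and converges uniformly. Apply Theorem 1(a), and Theorem 2 with $\nu=0$. ∎
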